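\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[round]{natbib}
\usepackage{hyperref}
\DeclareMathOperator{\med}{med}
\newcommand{\M}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\renewcommand{\thelemma}{S\arabic{lemma}}

\begin{document}

\title{\bf Convex Geodesic Bicombings for Mapping Class Groups and Hierarchically Hyperbolic Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the mapping class group of a finite-type surface acts properly and coboundedly by isometries on a complete metric space that has exactly one convex geodesic bicombing. The bicombing is consistent, reversible and invariant under all isometries, and the space is injective. The same holds for every hierarchically hyperbolic group. Teichm\"uller space and all geodesic Gromov hyperbolic spaces, locally compact or not, are equivariantly quasi-isometric to spaces of this kind. The invariant bicombings previously available for mapping class groups are either coarse or only conical. We construct each geodesic from finite sequences in which every interior point is a Fr\'echet mean of its two neighbors. In a space of fractional orientations of walls, we prove that these sequences converge at a rate independent of dimension, and that the limit does not depend on how the means are selected.
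\end{abstract}

\section{Introduction}
Beginning with the work of Busemann, and in group theory with that of \citet{Gr93}, convexity of the distance function has served as a metric form of nonpositive curvature. A flexible version asks for a \emph{consistent convex bicombing}. This is a choice of one geodesic for each pair of points, closed under passing to subsegments, such that the distance between any two chosen geodesics is a convex function of time \citep{Kl99,DL15}. CAT(0) spaces and normed spaces have this structure. A basic problem is to determine which groups act properly and coboundedly on such a space while preserving the bicombing.

\citet{DL15} solved this problem for hyperbolic groups, by showing that their injective hulls \citep{La13} carry a unique convex bicombing. \citet{Ha22} gave link conditions for simplicial complexes to have a unique convex bicombing, and called such spaces CUB spaces. These notions reach beyond CAT(0) geometry: a recent preprint constructs a hyperbolic group with no geometric CAT(0) action \citep{OA26}.

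Mapping class groups are a central test case. In genus at least three they do not act geometrically on CAT(0) spaces \citep{KL96,Br10}, although they have many coarse features of nonpositive curvature. They are coarse median \citep{BM11,Bo13} and hierarchically hyperbolic \citep{BHS19}, and they have invariant bicombings by fellow-traveling quasigeodesics \citep{DMS23,HHP23,Du25}. \citet{HHP23} proved that they act properly and coboundedly on injective spaces, and \citet{PZ24} gave another construction from systems of walls. An injective space has an invariant \emph{conical} bicombing \citep{La13}, for which the convexity inequality compares each time only with the two endpoints.

Conical bicombings need be neither convex nor consistent. The improvement procedures of \citet{DL15} and \citet{Ba24} use compactness of balls, and the uniqueness theorem of \citet{DL15} uses finite combinatorial dimension. The injective spaces above are not known to have either property. To our knowledge, it has remained open whether mapping class groups act properly and coboundedly on any space with an invariant consistent convex bicombing.

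In this paper we answer this question affirmatively, for all hierarchically hyperbolic groups and with uniqueness of the bicombing. Our construction shares a feature with the geodesic synthetic control method of \citet{KZOM25}: a linear reconstruction of one object from others can be imposed in a metric space by using a weighted Fr\'echet mean in place of the weighted average. In our case the reconstruction is given by the linear equations $u_i=(u_{i-1}+u_{i+1})/2$ that describe a segment, so that each point is required to equal a Fr\'echet mean of its two neighbors. Related discrete straightening schemes occur in \citet{DL15} and \citet{Ba24}. The difficulty here is that Fr\'echet means are not unique, and that there is no compactness with which to pass to a limit.

We resolve both points in a class of spaces dual to systems of walls. In these spaces we bound the distance between two points from below by a sum of two functions of one point each. The bound is nearly sharp at a given pair, and it holds on a neighborhood whose size does not shrink as the bound is sharpened. This gives convergence and uniqueness in every dimension, and it is the main new step. We then show that every hierarchically hyperbolic space is equivariantly quasi-isometric to a space of this class. That part adapts ideas of \citet{Bo18}, \citet{HHP23} and especially \citet{PZ24}, and we prove the version that we need.

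The remaining sections proceed as follows. Section~\ref{sec:pre} collects definitions and examples. Section~\ref{sec:dual} constructs the spaces and their geodesics, and Section~\ref{sec:model} uses them to model coarse median spaces. Section~\ref{sec:app} gives the applications, and Section~\ref{sec:dis} discusses the scope of the results. All proofs appear in the Supplementary Material that follows the references.

\section{Preliminaries on bicombings and medians}\label{sec:pre}
Let $(\M,d)$ be a metric space. Geodesics have constant speed and domain $[0,1]$. A \emph{bicombing} assigns to each pair $u,v\in\M$ a geodesic $\gamma_{u,v}$ from $u$ to $v$. It is \emph{convex} if $t\mapsto d(\gamma_{u,v}(t),\gamma_{u',v'}(t))$ is convex for all $u,v,u',v'$. It is \emph{consistent} if every affinely reparametrized subsegment of a chosen geodesic is a chosen geodesic, and \emph{reversible} if $\gamma_{v,u}(t)=\gamma_{u,v}(1-t)$. It is \emph{invariant} under an isometry $g$ if $g\gamma_{u,v}=\gamma_{gu,gv}$. An isometric action of a group $G$ is \emph{proper} if $\{g:d(u,gu)\le r\}$ is finite for all $u$ and $r$, and \emph{cobounded} if the translates of some ball cover $\M$.

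Following \citet{DL15}, a curve $\gamma$ is \emph{straight} if $t\mapsto d(z,\gamma(t))$ is convex for every $z\in\M$. Likewise, a sequence $u_0,\dots,u_n$ is \emph{straight} if $2d(z,u_i)\le d(z,u_{i-1})+d(z,u_{i+1})$ for all $z$ and $0<i<n$. Taking $z=u_i$ and then $z=u_n$ gives
\begin{equation}\label{eq:speed}
d(u_i,u_j)\le\frac{j-i}{n-i}\,d(u_i,u_n)\le\frac{j-i}{n}\,d(u_0,u_n),\qquad i<j.
\end{equation}
The same argument and the triangle inequality show that straight curves are geodesics. The geodesics of a convex bicombing are straight, because the bicombing contains the constant curves.

The space $\M$ is \emph{injective} if every family of closed balls $B(u_i,r_i)$ with $d(u_i,u_j)\le r_i+r_j$ has a common point. Injective spaces are complete, and every $1$-Lipschitz map from a subset of a metric space into an injective space has a $1$-Lipschitz extension \citep{AP56}.

A \emph{median algebra} is a set with a ternary operation that embeds in a power of $\{0,1\}$ with the majority operation. Identities of median algebras can therefore be checked in $\{0,1\}$. A finite median algebra $Q$ is the vertex set of a CAT(0) cube complex, whose dimension is the \emph{rank} of $Q$. We write $\mu_Q$ for the median and $d_Q$ for the number of hyperplanes separating two vertices.

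Let $Z$ be the vertex set of a connected graph, not necessarily locally finite, with path metric $\rho$, and let $\mu:Z^3\to Z$. A map $\lambda:Q\to Z$ is \emph{$K$-quasimedian} if $\rho(\lambda\mu_Q(p,q,r),\mu(\lambda p,\lambda q,\lambda r))\le K$ for all $p,q,r$. The map $\mu$ is a \emph{coarse median of rank at most $\nu$} \citep{Bo13} if there are a constant $\kappa\ge1$ and a function $\eta$ with the following properties.
\begin{itemize}
\item[(C1)] $\rho(\mu(x,y,z),\mu(x',y',z'))\le\kappa\{\rho(x,x')+\rho(y,y')+\rho(z,z')\}+\kappa$.
\item[(C2)] For every set $S\subset Z$ of at most $n$ points, there are a finite median algebra $Q$ of rank at most $\nu$, a map $\pi:S\to Q$ and an $\eta(n)$-quasimedian map $\lambda:Q\to Z$ with $\rho(x,\lambda\pi x)\le\eta(n)$ for $x\in S$.
\end{itemize}
The \emph{interval} between $a,b\in Z$ is $[a,b]=\{\mu(a,b,x):x\in Z\}$. A nonempty set $A\subset Z$ is \emph{$K$-convex} if $[a,b]$ lies in the $K$-neighborhood of $A$ for all $a,b\in A$. We regard a geodesic space as a graph by joining points at distance at most one, which changes the metric by an equivariant quasi-isometry.

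The following coarse median spaces motivate our results.

\begin{example}[Hyperbolic Spaces]\label{ex:hyp}
In a geodesic Gromov hyperbolic space, let $\mu(x,y,z)$ be a point uniformly close to the three sides of a triangle with vertices $x,y,z$. The acting group may be the full isometry group. Curve graphs are examples that are not locally finite.
\end{example}

\begin{example}[Hierarchically Hyperbolic Groups]\label{ex:hhg}
A hierarchically hyperbolic space has a family of projections to hyperbolic spaces, and $\mu(x,y,z)$ is a point whose projections are close to centers of the projected triangles \citep{BHS19}. A hierarchically hyperbolic group preserves such a structure on its Cayley graph. Mapping class groups of finite-type surfaces are examples.
\end{example}

\begin{example}[Teichm\"uller Space]\label{ex:teich}
Teichm\"uller space with the Teichm\"uller metric is hierarchically hyperbolic, and the mapping class group preserves the structure; see \citet{BHS19} and the references there.
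\end{example}

\section{Convex geodesics in spaces dual to walls}\label{sec:dual}
\subsection{Construction of the space}
Let $\cH$ be a set, whose elements we call \emph{half-spaces}, with a strict partial order $\prec$ and an involution $h\mapsto h^*$. A \emph{fractional orientation} is a function $u:\cH\to[0,1]$ such that
\begin{equation}\label{eq:orient}
u(h)+u(h^*)=1,\qquad h\prec k\ \Longrightarrow\ u(h)=0\ \text{ or }\ u(k)=1.
\end{equation}
Let $\cU$ be the set of fractional orientations. A \emph{chain} is a finite, possibly empty, totally ordered subset $c\subset\cH$. Put $\phi_c(u)=\sum_{h\in c}u(h)$ and define
\[
d(u,v)=\sup_c\{\phi_c(u)-\phi_c(v)\},\qquad
e_h(u)=\sup\{\phi_c(u):k\preceq h\text{ for all }k\in c\}.
\]
We call $e_h(u)$ the \emph{depth} of $u$ in $h$.

\begin{assumption}\label{ass:poc}\hfill
\begin{itemize}
\item[(i)] If $h\prec k$ then $k^*\prec h^*$. No $h$ satisfies $h\preceq h^*$.
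\item[(ii)] A base point $o\in\cU$ is given with $e_h(o)<\infty$ for all $h\in\cH$.
\end{itemize}
\end{assumption}

Replacing a chain by its image under $*$ shows that $d$ is symmetric. The triangle inequality is immediate, and $|u(h)-v(h)|\le d(u,v)$. Thus $d$ is a metric on
\[
\M=\{u\in\cU:d(u,o)<\infty\}.
\]
Each $e_h$ is finite and $1$-Lipschitz on $\M$.

For finite $\cH$ this is the cube complex of \citet{Sa95} with its $\ell^\infty$ metric, which is known to be injective \citep{MT83,Bo20}. Convex bicombings for $\ell^p$ metrics on cube complexes are studied by \citet{HHP25}. In a cube complex only finitely many walls separate two points. Assumption~\ref{ass:poc} imposes no such condition, and this freedom is needed in Section~\ref{sec:model}.

\begin{proposition}[Injectivity]\label{prp:inj}
Under Assumption~\ref{ass:poc}, the space $(\M,d)$ is injective and is closed under the coordinatewise median $\med$.
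\end{proposition}

\subsection{Geodesics from Fr\'echet means}
Give $\M^2$ the average of the two coordinate distances, and extend $(u,u)\mapsto u$ by injectivity. This yields a map $M:\M^2\to\M$ with
\begin{equation}\label{eq:mean}
M(u,u)=u,\qquad d(M(u,v),M(u',v'))\le\tfrac12d(u,u')+\tfrac12d(v,v').
\end{equation}
The point $M(u,v)$ is a midpoint of $u$ and $v$, so it minimizes $\frac12d^2(\cdot,u)+\frac12d^2(\cdot,v)$. Hence $M$ is a selection of Fr\'echet means. We do not require it to be invariant or symmetric. For $u,v\in\M$ and $n\ge2$, consider the system
\begin{equation}\label{eq:system}
u_0=u,\qquad u_n=v,\qquad u_i=M(u_{i-1},u_{i+1}),\quad 0<i<n.
\end{equation}

Inequality \eqref{eq:mean} compares two solutions that use the same $M$ and the same $n$. To compare different selections and different values of $n$, we use the following description of the metric.

\begin{proposition}[Local splitting of the distance]\label{prp:split}
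Suppose that Assumption~\ref{ass:poc} holds, and let $u,v\in\M$.
\begin{itemize}
\item[(i)] If $u(h)>0$ and $v(h^*)>0$, then $d(u,v)\ge e_h(u)+e_{h^*}(v)-1$.
\item[(ii)] If $0<D<d(u,v)$, there is $h\in\cH$ such that $e_h(u)+e_{h^*}(v)-1\ge D$ and both $u(h)$ and $v(h^*)$ are at least $\min(D/2,1)$.
\item[(iii)] For each $h\in\cH$ there is $z\in\M$ such that $e_h(w)=d(z,w)$ whenever $d(u,w)\le e_h(u)/2$.
\end{itemize}
\end{proposition}

The supremum defining $d(u,v)$ need not be attained. What matters is that the lower bound on $u(h)$ and $v(h^*)$ in part~(ii) does not deteriorate as $D$ increases to $d(u,v)$. Parts (i) and (iii) then apply on a fixed neighborhood of $(u,v)$.

\begin{proposition}[Comparison of straight triples]\label{prp:comp}
Suppose that Assumption~\ref{ass:poc} holds. Let $(u_-,u_0,u_+)$ and $(v_-,v_0,v_+)$ be straight sequences in $\M$ with $d(u_0,u_\pm)\le s$ and $d(v_0,v_\pm)\le s$, where $s<1/2$. If $d(u_0,v_0)>4s$, then
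\[
2d(u_0,v_0)\le d(u_-,v_-)+d(u_+,v_+).
\]
\end{proposition}

\begin{theorem}[Existence and uniqueness]\label{thm:cub}
Suppose that Assumption~\ref{ass:poc} holds. Then
\begin{itemize}
\item[(i)] Any $u,v\in\M$ are joined by exactly one straight curve $\gamma_{u,v}$.
\item[(ii)] These curves form a convex bicombing, and it is the only convex bicombing on $\M$. It is consistent, reversible and invariant under every isometry of $\M$.
\item[(iii)] For every $M$ satisfying \eqref{eq:mean}, system \eqref{eq:system} has a unique solution. If $n>2d(u,v)$, then
\[
\max_{0\le i\le n}d\bigl(u_i,\gamma_{u,v}(i/n)\bigr)\le\frac{4d(u,v)}{n}.
\]
\item[(iv)] Every depth function $e_h$ is convex along every $\gamma_{u,v}$.
\end{itemize}
\end{theorem}

Theorem~\ref{thm:cub} shows that the arbitrary choice of $M$ disappears in the limit, which is how invariance arises. Injectivity alone would not suffice for uniqueness: \citet{DL15} exhibit a compact injective space with two different convex bicombings.

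\section{Equivariant models for coarse median spaces}\label{sec:model}
\subsection{Walls with coarsely convex sides}
We next attach a space of the preceding type to a coarse median space $(Z,\rho,\mu)$ with an action of a group $G$.

\begin{assumption}\label{ass:cm}
There are an integer $\nu\ge1$ and a constant $\kappa\ge1$ such that the following hold.
\begin{itemize}
\item[(i)] The map $\mu$ is a coarse median of rank at most $\nu$ on the connected graph $Z$.
\item[(ii)] For all $a,b\in Z$ there are a finite median algebra $Q$ of rank at most $\nu$ and a $\kappa$-quasimedian map $\lambda:Q\to Z$ such that $[a,b]$ lies in the $\kappa$-neighborhood of $\lambda(Q)$ and
\[
\kappa^{-1}d_Q(p,q)-\kappa\le\rho(\lambda p,\lambda q)\le\kappa\,d_Q(p,q)+\kappa,\qquad p,q\in Q.
\]
\item[(iii)] The group $G$ acts by graph automorphisms, and $\rho(g\mu(x,y,z),\mu(gx,gy,gz))\le\kappa$ for all $g\in G$ and $x,y,z\in Z$.
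\end{itemize}
\end{assumption}

Part~(ii) is a form of the condition of quasicubical intervals in \citet{HHP23}. Section~\ref{sec:ver} of the Supplement verifies Assumption~\ref{ass:cm} for Examples~\ref{ex:hyp}--\ref{ex:teich}.

A \emph{$K$-wall} is an ordered pair $h=(A_h,B_h)$ of distinct $K$-convex sets that cover $Z$, such that each edge has both endpoints in $A_h$ or both in $B_h$. Let $K_0$ be the constant of Lemma~\ref{lem:hull} in the Supplement, and let $\cH$ consist of all $G$-translates of $K_0$-walls. Define
\[
h^*=(B_h,A_h),\qquad h\prec k\iff A_h\cap B_k=\emptyset,
\]
and, for $x\in Z$,
\[
\iota(x)(h)=\begin{cases}1,&x\in A_h\setminus B_h,\\ 1/2,&x\in A_h\cap B_h,\\ 0,&x\in B_h\setminus A_h.\end{cases}
\]
The group acts on orientations by $(gu)(h)=u(g^{-1}h)$. As base point we take any point of $\iota(Z)$.

\begin{theorem}[Equivariant convex model]\label{thm:model}
Suppose that Assumption~\ref{ass:cm} holds. Then these data satisfy Assumption~\ref{ass:poc}, the group $G$ acts on $\M$ by isometries, and $\iota:Z\to\M$ is equivariant. There is a constant $C\ge1$, depending only on the parameters in Assumption~\ref{ass:cm}, such that
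\begin{itemize}
\item[(i)] $C^{-1}\rho(x,y)-C\le d(\iota x,\iota y)\le\rho(x,y)$ for all $x,y\in Z$;
\item[(ii)] every point of $\M$ is within $C$ of $\iota(Z)$;
\item[(iii)] $d(\iota\mu(x,y,z),\med(\iota x,\iota y,\iota z))\le C$ for all $x,y,z\in Z$.
\end{itemize}
In particular, $Z$ is $G$-equivariantly quasi-isometric to an injective space with a unique convex bicombing.
\end{theorem}

Part~(ii) is essential. Every finitely generated group acts properly by affine isometries on an $\ell^\infty$ space, so an invariant convex bicombing places no restriction on a group unless the action is cobounded.

\begin{remark}[Relation to earlier wall constructions]
The idea of dualizing a family of walls that is not locally finite, measuring distance by chains, and proving that the original space is coarsely dense in the dual is due to \citet{PZ24}. We allow the two sides of a wall to overlap and orientations to take fractional values, so that Theorem~\ref{thm:cub} applies directly to the dual.
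\end{remark}

\subsection{Convex subsets}
A subset of $\M$ is \emph{$\gamma$-convex} if it contains $\gamma_{u,v}$ whenever it contains $u$ and $v$. For $Y\subset Z$, define
\[
\mathcal C(Y)=\{u\in\M:u(h)=0\text{ for every }h\in\cH\text{ with }A_h\cap Y=\emptyset\}.
\]

\begin{corollary}[Exact convexity from coarse convexity]\label{cor:convex}
Suppose that Assumption~\ref{ass:cm} holds. For every $K$ there is $R$ with the following property. If $Y\subset Z$ is $K$-convex, then $\mathcal C(Y)$ is closed and $\gamma$-convex, contains $\iota(Y)$, and lies in the $R$-neighborhood of $\iota(Y)$. Moreover, $\mathcal C(gY)=g\,\mathcal C(Y)$ for all $g\in G$.
\end{corollary}

\section{Applications}\label{sec:app}
\subsection{Mapping class groups}
A finitely generated group acts properly and coboundedly on its Cayley graph, and both properties pass through equivariant quasi-isometries. Applying Theorems~\ref{thm:cub} and~\ref{thm:model} to Example~\ref{ex:hhg} therefore gives our main conclusion.

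\begin{corollary}[Mapping class groups and hierarchically hyperbolic groups]\label{cor:mcg}
Let $G$ be the mapping class group of a finite-type surface, or any hierarchically hyperbolic group. Then $G$ acts properly and coboundedly by isometries on an injective metric space that has a unique convex bicombing. This bicombing is consistent, reversible and $G$-invariant.
\end{corollary}

By Corollary~\ref{cor:convex}, every subgroup that is $K$-convex for some $K$ acts coboundedly on a closed $\gamma$-convex subset of the same space. This applies to all hierarchically quasiconvex subgroups, including convex cocompact subgroups and multicurve stabilizers in mapping class groups.

\subsection{Hyperbolic spaces and Teichm\"uller space}
Neither theorem assumes local finiteness or cocompactness. Examples~\ref{ex:hyp} and~\ref{ex:teich} thus give the following.

\begin{corollary}[Hyperbolic spaces and Teichm\"uller space]\label{cor:hyp}
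Every geodesic Gromov hyperbolic space is quasi-isometric to an injective space with a unique convex bicombing, equivariantly for its full isometry group. The same holds for Teichm\"uller space with the Teichm\"uller metric, equivariantly for the mapping class group.
\end{corollary}

The first assertion extends the convexification of hyperbolic groups by \citet{DL15} to arbitrary isometric actions on geodesic hyperbolic spaces, at the cost of local compactness of the model.

\section{Discussion}\label{sec:dis}
We have replaced the coarse nonpositive curvature of mapping class groups by an exact convexity inequality that holds at every scale. The geodesics are limits of solutions of a system of Fr\'echet mean equations, and the local splitting of the distance makes this limit canonical.

The space $\M$ is in general infinite-dimensional and not locally compact. The action in Corollary~\ref{cor:mcg} is cobounded, and we do not claim that it is cocompact. Results that require a proper finite-dimensional space, such as that of \citet{KR17} on the Farrell--Jones conjecture, therefore do not apply directly. Uniqueness refers to straight geodesics; as in $\ell^\infty$, two points may be joined by many other geodesics. Finally, we use the coarse median structure in an essential way, and we make no claim about arbitrary groups acting properly and coboundedly on injective spaces.

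\clearpage
\begin{center}{\large\bf SUPPLEMENTARY MATERIAL}\end{center}
\setcounter{section}{0}
\setcounter{equation}{0}
\renewcommand{\thesection}{S.\arabic{section}}
\renewcommand{\theequation}{S\arabic{equation}}
\renewcommand{\theHsection}{supp.\arabic{section}}
\renewcommand{\theHequation}{supp.\arabic{equation}}

\section{Verification of Assumption 4.1}\label{sec:ver}
All three examples are hierarchically hyperbolic spaces; in Example~\ref{ex:hyp} the only projection is the identity. We use two published results about such a space. All constants depend only on its structure constants and, in the second result, on $\theta$.

First, any three points have a point $\mu(x,y,z)$ whose projections are uniformly close to centers of the projected triangles, and $\mu$ is a coarse median of finite rank \citep[Theorem 7.3]{BHS19}. This is part~(i). By the uniqueness axiom, points with uniformly close projections are uniformly close. A group of isometries preserving the structure therefore preserves $\mu$ up to uniform error, which is part~(iii).

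Second, let $H_\theta(a,b)$ be the set of points whose projections all lie within $\theta$ of geodesics between the projections of $a$ and $b$. For each sufficiently large $\theta$, there is a uniformly quasimedian, uniform quasi-isometry to $H_\theta(a,b)$ from a finite CAT(0) cube complex of uniformly bounded dimension \citep[Theorem 2.1]{BHS21}. The description of $\mu$ gives $[a,b]\subset H_\theta(a,b)$ for a uniform $\theta$, so part~(ii) follows.

The same description shows that a hierarchically quasiconvex set $Y$ is $K$-convex for some $K$. Indeed, for $a,b\in Y$ every projection of $\mu(a,b,x)$ is uniformly close to the quasiconvex projection of $Y$, and the definition of hierarchical quasiconvexity then places $\mu(a,b,x)$ uniformly close to $Y$.

\section{Auxiliary results on coarse medians}\label{sec:aux}
Assumption~\ref{ass:cm} is in force throughout this section. We write $x\approx y$ for $\rho(x,y)=O(1)$. Implied constants depend only on the parameters of Assumption~\ref{ass:cm} and on $K$, $N$ and $E$ where these occur.

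For a fixed expression $t$ in the median operation, (C1), (C2) and induction on $t$ give $t(x_1,\dots,x_n)\approx\lambda t(\pi x_1,\dots,\pi x_n)$. Hence every identity of median algebras holds in $Z$ up to bounded error. We use this without further comment, in particular to permute the arguments of $\mu$.

Lemma~\ref{lem:height} follows the construction of contractions in \citet{HHP23}, which builds on \citet{Bo20}. Lemmas~\ref{lem:hull} and~\ref{lem:gate} are due to \citet{Bo18}. Lemma~\ref{lem:helly} is a version of the coarse Helly theorem of \citet{HHP23}.

\begin{lemma}[Height functions]\label{lem:height}
There is $K_1\ge1$ such that for all $a,b\in Z$ there is a $K_1$-Lipschitz function $\Phi:Z\to\mathbb R$ satisfying
\[
\Phi(b)-\Phi(a)\ge\frac{\rho(a,b)}{\kappa\nu}-K_1,\qquad
\bigl|\Phi(\mu(x,y,z))-\med(\Phi x,\Phi y,\Phi z)\bigr|\le K_1
\]
for all $x,y,z\in Z$.
\end{lemma}

\begin{proof}
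Take $Q$ and $\lambda$ for $[a,b]$, and choose $p:Z\to Q$ with $\rho(\lambda p(x),\mu(a,b,x))\le\kappa$. By (C1), adjacent vertices have images under $p$ at bounded distance. In a median algebra the map $x\mapsto\mu(a,b,x)$ preserves medians. Hence $\lambda p(\mu(x,y,z))\approx\lambda\mu_Q(px,py,pz)$, and $p$ preserves medians up to bounded error.

Since $\lambda p(a)\approx a$ and $\lambda p(b)\approx b$, at least $\rho(a,b)/\kappa-O(1)$ half-spaces of $Q$ contain $p(b)$ but not $p(a)$. Any two of them are nested or cross, and at most $\nu$ cross pairwise. By Dilworth's theorem, a fraction at least $1/\nu$ of them are totally ordered by inclusion. Let $f(q)$ count the members of this nested family that contain $q$. Then $f$ is $1$-Lipschitz and preserves medians, and $\Phi=f\circ p$ has the required properties.
\end{proof}

\begin{lemma}[Monotone sequences]\label{lem:mono}
If $\rho(\mu(x_{j-1},x_j,x_N),x_j)\le E$ for $1\le j\le N$, then
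\[
\sum_{j=1}^N\rho(x_{j-1},x_j)\le\kappa^2\rho(x_0,x_N)+O(1).
\]
\end{lemma}

\begin{proof}
The point $x_0$ is at bounded distance from $[x_0,x_N]$. If $x_{j-1}\approx\mu(x_0,x_N,w)$, then
\[
x_j\approx\mu(\mu(x_0,x_N,w),x_j,x_N)\approx\mu(x_0,x_N,\mu(w,x_j,x_N)).
\]
By induction every $x_j$ is at bounded distance from $[x_0,x_N]$. Take $Q$ and $\lambda$ for this interval, and choose $q_j$ with $\lambda q_j\approx x_j$. Then $m_j=\mu_Q(q_{j-1},q_j,q_N)$ satisfies $d_Q(q_j,m_j)=O(1)$. Counting hyperplanes gives
\[
d_Q(q_{j-1},q_j)=d_Q(q_{j-1},q_N)-d_Q(q_j,q_N)+2d_Q(q_j,m_j).
\]
Summing over $j$ and applying Assumption~\ref{ass:cm}(ii) proves the claim.
\end{proof}

For $S\subset Z$, put $J(S)=S\cup\bigcup_{a,b\in S}[a,b]$. We use the same notation in a median algebra.

\begin{lemma}[Hulls]\label{lem:hull}
There is $K_0$ such that $J^\nu(S)$ is $K_0$-convex for every nonempty $S\subset Z$.
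\end{lemma}

\begin{proof}
In a median algebra of rank at most $\nu$, the operation $J^\nu$ produces the convex hull, so that $J^{\nu+1}=J^\nu$ \citep[Lemma 6.4]{Bo13}. A point $x\in J^{\nu+1}(S)$ is the value of an expression of bounded size in the points of a finite set $S'\subset S$ and some auxiliary points. Apply (C2) to all of these points. The same expression evaluated in $Q$ gives $q\in J^{\nu+1}(\pi S')=J^\nu(\pi S')$ with $\lambda q\approx x$.

Take an expression witnessing $q\in J^\nu(\pi S')$. Evaluate it in $Z$, replacing each initial point $\pi s$ by $s$ and each auxiliary point $r$ by $\lambda r$. The result lies in $J^\nu(S)$ and is at bounded distance from $\lambda q$, hence from $x$.
\end{proof}

\begin{lemma}[Gates]\label{lem:gate}
If $A$ is $K$-convex and $x\in Z$, there is $y\in A$ such that $\mu(y,a,x)\approx y$ for all $a\in A$. We call $y$ a gate of $x$ in $A$.
\end{lemma}

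\begin{proof}
For $y\in A$, put $\delta(y)=\sup_{a\in A}\rho(\mu(y,a,x),y)$. This is finite by (C1), since $\mu(y,a,y)\approx y$, and it is attained because $\rho$ is integer-valued. Let $y_0\in A$ attain the minimum $\delta$ of $\delta(\cdot)$, and put $N=\lceil\kappa^2\rceil+1$.

For $j=1,\dots,N$, choose $a_j\in A$ with $\rho(\mu(y_{j-1},a_j,x),y_{j-1})\ge\delta$, and choose $y_j\in A$ within $K$ of $\mu(y_{j-1},a_j,x)$. Then $y_j\approx t_j$, where $t_0=y_0$ and $t_j=\mu(t_{j-1},a_j,x)$. These expressions satisfy the median identities
\[
\mu(t_0,t_N,x)=t_N,\qquad \mu(t_{j-1},t_j,t_N)=t_j.
\]
Indeed, in $\{0,1\}$ the sequence $t_j$ changes value at most once, and only to the value of $x$. Since $y_N\in A$, the first identity gives $\rho(y_0,y_N)\le\delta+O(1)$. The second allows us to apply Lemma~\ref{lem:mono}, which yields $N(\delta-K)\le\kappa^2\delta+O(1)$. Thus $\delta=O(1)$.
\end{proof}

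\begin{lemma}[Coarse Helly property]\label{lem:helly}
Let $\mathcal A$ be a nonempty family of pairwise intersecting $K$-convex sets, and suppose that $\sup_{A\in\mathcal A}\rho(x,A)<\infty$ for some $x\in Z$. Then some point of $Z$ is within $O(1)$ of every $A\in\mathcal A$.
\end{lemma}

\begin{proof}
Let $r=\min_x\max_{A\in\mathcal A}\rho(x,A)$, attained at $x_0$, and put $N=\lceil\kappa^3\nu K_1\rceil+1$. For $j=1,\dots,N$, choose $A_j\in\mathcal A$ with $\rho(x_{j-1},A_j)\ge r$, and let $x_j$ be a gate of $x_{j-1}$ in $A_j$.

For $i<j$ and $w\in A_i\cap A_j$ we have $x_j\approx\mu(w,x_{j-1},x_j)$. Convexity of $A_i$ and induction on $j$ show that $\rho(x_j,A_i)=O(1)$ for all $j\ge i$. In particular, $x_N$ is at bounded distance from every $A_j$, and the gate property gives $\mu(x_{j-1},x_j,x_N)\approx x_j$. By Lemma~\ref{lem:mono},
\[
Nr\le\kappa^2\rho(x_0,x_N)+O(1).
\]

Let $\Phi$ be a height function for $(x_0,x_N)$, and choose $a_j\in A_j$ within $r$ of $x_0$. Since $x_j\approx\mu(x_j,a_j,x_{j-1})$, we have $\Phi(x_j)\le\max\{\Phi(a_j),\Phi(x_{j-1})\}+O(1)$. Hence $\Phi(x_N)\le\Phi(x_0)+K_1r+O(1)$, and so $\rho(x_0,x_N)\le\kappa\nu K_1r+O(1)$. The two estimates and the choice of $N$ give $r=O(1)$.
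\end{proof}

\begin{lemma}[Separation by walls]\label{lem:sep}
There is $\beta>0$ such that, for every $K$-convex set $A$ and every $x\in Z$, there are $K_0$-walls $h_1\prec\dots\prec h_m$ with $m\ge\beta\rho(x,A)-O(1)$ that satisfy $A\cap B_{h_i}=\emptyset$ and $x\notin A_{h_i}$ for all $i$.
\end{lemma}

\begin{proof}
Let $y$ be a gate of $x$ in $A$, and let $\Phi$ be a height function for $(y,x)$. There is $E_0=O(1)$ with $\med(\Phi y,\Phi a,\Phi x)\le\Phi(y)+E_0$ for all $a\in A$. Put
\[
T=(2\nu+2)K_1,\qquad t_i=\Phi(y)+E_0+iT,
\]
and let $m$ be the number of integers $i\ge1$ with $t_{i+1}\le\Phi(x)$. Then $m\ge\rho(x,A)/(\kappa\nu T)-O(1)$. There is nothing more to prove if $m=0$. Otherwise $\Phi(x)>t_0$, and the median inequality forces $\Phi\le t_0$ on $A$.

For $1\le i\le m$, define
\[
A_{h_i}=J^\nu(\{\Phi\le t_i+K_1\}),\qquad B_{h_i}=J^\nu(\{\Phi\ge t_i\}).
\]
These sets contain $y$ and $x$, respectively, and they are $K_0$-convex by Lemma~\ref{lem:hull}. They cover $Z$, and each edge lies in one of them because $\Phi$ is $K_1$-Lipschitz. One application of $J$ raises the supremum of $\Phi$, or lowers its infimum, by at most $K_1$. Thus
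\[
A_{h_i}\subset\{\Phi\le t_i+(\nu+1)K_1\},\qquad B_{h_i}\subset\{\Phi\ge t_i-\nu K_1\}.
\]
It follows that $A\cap B_{h_i}=\emptyset$, that $x\notin A_{h_i}$, and that $A_{h_i}\cap B_{h_j}=\emptyset$ for $i<j$. In particular $A_{h_i}\ne B_{h_i}$, so each $h_i$ is a $K_0$-wall.
\end{proof}

\section{Proofs}
\subsection{Proof of Proposition 3.1}
Let $c=\{h_1\prec\dots\prec h_m\}$ and $u\in\cU$. By \eqref{eq:orient}, the values $u(h_i)$ consist of zeros, then at most one fractional value, then ones. Hence
\begin{equation}\label{eq:clamp}
u(h_i)=\min\bigl\{1,\,(\phi_c(u)-(m-i))_+\bigr\}.
\end{equation}
The set $\cU$ is closed under $\med$: for $h\prec k$, among three orientations either two vanish at $h$ or two equal one at $k$. Since \eqref{eq:clamp} is nondecreasing in $\phi_c(u)$, we also have
\begin{equation}\label{eq:medhom}
\phi_c(\med(u,v,w))=\med(\phi_c(u),\phi_c(v),\phi_c(w)).
\end{equation}

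We first show that, for $u,v\in\M$ and $0\le r\le D=d(u,v)$, there is $w\in\M$ with $d(u,w)\le r$ and $d(w,v)\le D-r$. Let $P=\{h:u(h)<v(h)\}$. For $h\in P$, put $\delta(h)=v(h)-u(h)$, and let $a(h)$ be the supremum of $\sum_{k\in c}\delta(k)$ over chains $c\subset P$ all of whose elements are strictly above $h$. Define
\[
w(h)=u(h)+\min\{\delta(h),(r-a(h))_+\},\qquad w(h^*)=1-w(h),\qquad h\in P,
\]
and put $w=u$ wherever $u$ and $v$ agree. Each coordinate of $w$ lies between those of $u$ and $v$.

Suppose that $h\prec k$, $w(h)>0$ and $w(k)<1$. As $u,v\in\cU$, either $v(h)>0$ and $u(k)<1$, or $u(h)>0$ and $v(k)<1$. Passing to $k^*\prec h^*$ if necessary, assume the former. Then $u(h)=0$ and $v(k)=1$, so $h,k\in P$. Now $w(h)>0$ gives $r>a(h)\ge a(k)+\delta(k)$, whence $w(k)=1$, a contradiction. Thus $w\in\cU$.

In bounding $\phi_c(w)-\phi_c(u)$ or $\phi_c(v)-\phi_c(w)$ we may discard nonpositive terms. So assume that $c\subset P$ is nonempty and that all terms are positive. In the first case, with $h=\min c$, the sum is at most $w(h)-u(h)+a(h)\le r$. In the second case, with $h=\max c$, we have $v(h)-w(h)\le\delta(h)+a(h)-r$. The sum is then at most $\sum_{k\in c}\delta(k)+a(h)-r\le D-r$. This proves the claim.

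Consequently, closed balls with $d(u_i,u_j)\le r_i+r_j$ intersect pairwise. A ball of $\M$ has the form
\[
B(u,r)=\bigcap_c\{w\in\cU:|\phi_c(w)-\phi_c(u)|\le r\}.
\]
It is compact in the product topology of $[0,1]^{\cH}$. By \eqref{eq:medhom}, it contains the median of any triple with two entries in it; in particular $\M$ is closed under $\med$.

Given $n\ge3$ pairwise intersecting balls, choose by induction a point $w_i$ in all but possibly the $i$th ball, for $i=1,2,3$. Then $\med(w_1,w_2,w_3)$ lies in all $n$ balls. Compactness extends the conclusion to arbitrary families.\qed

\subsection{Proof of Proposition 3.2}
\begin{proof}[Proof of (i)]
Let $c$ be a chain with largest element $h$, and let $c'$ be a chain with largest element $h^*$. Then $c''=c\cup\{k^*:k\in c'\}$ is a chain. Since $v(h)<1$, we have $v(k)=0$ for $k\prec h$. Since $u(h)>0$, we have $u(k)=1$ for $k\succ h$. Therefore
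\[
\phi_{c''}(u)-\phi_{c''}(v)=\phi_c(u)+\phi_{c'}(v)-1.
\]
Taking suprema over $c$ and $c'$ proves the claim.
\end{proof}

\begin{proof}[Proof of (ii)]
Choose a chain $c=\{h_1\prec\dots\prec h_m\}$ such that $p=\phi_c(u)$ and $q=\phi_c(v)$ satisfy $p-q\ge D$. Choose $i$ with $m-i\le(p+q)/2\le m-i+1$, and put $h=h_i$. By \eqref{eq:clamp}, both $u(h)$ and $1-v(h)$ are at least $\min(D/2,1)$.

Now use $u(k)-v(k)\le u(k)$ for $k\prec h$, and $u(k)-v(k)\le v(k^*)$ for $k\succ h$. Together with $u(h)-v(h)=u(h)+v(h^*)-1$, these give $p-q\le e_h(u)+e_{h^*}(v)-1$.
\end{proof}

\begin{proof}[Proof of (iii)]
Let $\Lambda=\{k:k\preceq h\}$ and $\Lambda^*=\{k:h^*\preceq k\}$. These sets are disjoint by Assumption~\ref{ass:poc}(i), and the involution exchanges them. Put $z=0$ on $\Lambda$, $z=1$ on $\Lambda^*$, and $z=u$ elsewhere.

Suppose that $k\prec l$, $z(k)>0$ and $z(l)<1$. Then $k\notin\Lambda$ and $l\notin\Lambda^*$, and hence also $l\notin\Lambda$ and $k\notin\Lambda^*$. So $z$ agrees with $u$ at $k$ and $l$, contradicting $u\in\cU$. Thus $z\in\cU$.

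We claim that for every $w\in\M$,
\begin{equation}\label{eq:gatedist}
e_h(w)\le d(w,z)\le\max\{e_h(w),d(w,u)\}.
\end{equation}
The first inequality follows by using chains in $\Lambda$. For the second, consider $\phi_c(w)-\phi_c(z)$. Elements of $\Lambda^*$ contribute nonpositive terms, so assume $c\cap\Lambda^*=\emptyset$. If $u$ vanishes on $c\cap\Lambda$, then $z=u$ on $c$, and the sum is at most $d(w,u)$. Otherwise $u(k)>0$ for some $k\in c\cap\Lambda$. Every element of $c\setminus\Lambda$ lies above $k$, so $z=u=1$ there, and the sum is at most $\phi_{c\cap\Lambda}(w)\le e_h(w)$.

This proves \eqref{eq:gatedist}, and in particular $z\in\M$. If $d(u,w)\le e_h(u)/2$, then $e_h(w)\ge e_h(u)-d(u,w)\ge d(u,w)$, so \eqref{eq:gatedist} gives $d(w,z)=e_h(w)$.
\end{proof}

\subsection{Proof of Proposition 3.3}
Let $4s<D<d(u_0,v_0)$, and choose $h$ by Proposition~\ref{prp:split}(ii). Both $u_0(h)$ and $v_0(h^*)$ are at least $\min(D/2,1)>2s$. Hence $u_\pm(h)>0$ and $v_\pm(h^*)>0$.

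Moreover $e_h(u_0)\ge u_0(h)>2s$. By Proposition~\ref{prp:split}(iii), $e_h$ agrees with the distance from a single point at $u_-,u_0,u_+$. Straightness gives $2e_h(u_0)\le e_h(u_-)+e_h(u_+)$. The same argument applies to $e_{h^*}$ and the second triple. Using Proposition~\ref{prp:split}(i) in the last step,
\begin{align*}
2D&\le2\{e_h(u_0)+e_{h^*}(v_0)-1\}\\
&\le\{e_h(u_-)+e_{h^*}(v_-)-1\}+\{e_h(u_+)+e_{h^*}(v_+)-1\}\\
&\le d(u_-,v_-)+d(u_+,v_+).
\end{align*}
Now let $D$ increase to $d(u_0,v_0)$.\qed

\subsection{Proof of Theorem 3.1}
Fix $u,v\in\M$ and put $L=d(u,v)$.

\emph{The discrete system.} On sequences with endpoints $u,v$, use the complete metric $\max_{0<i<n}d(u_i,u_i')/\{i(n-i)\}$. The average of $j(n-j)$ over $j=i\pm1$ is $i(n-i)-1$. By \eqref{eq:mean}, simultaneously replacing each interior $u_i$ by $M(u_{i-1},u_{i+1})$ is therefore a contraction with factor at most $1-4/n^2$. Hence \eqref{eq:system} has a unique solution $u^{(n)}$. It is straight, because
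\[
d(z,u_i)=d(M(z,z),M(u_{i-1},u_{i+1}))\le\tfrac12d(z,u_{i-1})+\tfrac12d(z,u_{i+1}).
\]

\emph{A uniform estimate.} Let $(u_i)_{i=0}^n$ and $(v_i)_{i=0}^n$ be any two straight sequences from $u$ to $v$, where $n>2L$. Then
\begin{equation}\label{eq:rate}
\max_i d(u_i,v_i)\le4L/n.
\end{equation}
Indeed, their steps are at most $s=L/n<1/2$ by \eqref{eq:speed}. If \eqref{eq:rate} failed, the first index $i$ attaining the maximum would be interior, with $d(u_i,v_i)>4s$ and
\[
d(u_{i-1},v_{i-1})+d(u_{i+1},v_{i+1})<2d(u_i,v_i).
\]
This contradicts Proposition~\ref{prp:comp}.

\emph{Existence.} The even-indexed terms of $u^{(2n)}$ form a straight sequence. By \eqref{eq:rate}, $d(u_i^{(n)},u_{2i}^{(2n)})\le4L/n$ for $n>2L$. Thus, for each dyadic $t\in[0,1]$, the points $u^{(2^l)}_{t2^l}$ form a Cauchy sequence as $l\to\infty$. Call the limit $\gamma(t)$. By \eqref{eq:speed}, $\gamma$ is $L$-Lipschitz, so it extends to $[0,1]$. The convexity inequalities for $d(z,\cdot)$ pass to the limit, and $\gamma$ is a straight curve from $u$ to $v$.

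\emph{Convexity.} We use the following elementary criterion. A continuous function $f$ on $[0,1]$ is convex if, for each $t\in(0,1)$, the inequality $2f(t)\le f(t-\varepsilon)+f(t+\varepsilon)$ holds for all sufficiently small $\varepsilon>0$. Otherwise $f$ exceeds one of its chords, and the first point at which the excess is maximal violates the inequality.

Let $\gamma,\gamma'$ be any two straight curves, and put $f(t)=d(\gamma(t),\gamma'(t))$. The inequality is trivial where $f(t)=0$. Where $f(t)>0$, it follows for small $\varepsilon$ from Proposition~\ref{prp:comp}. Hence $f$ is convex.

\emph{Conclusion.} If $\gamma$ and $\gamma'$ have the same endpoints, convexity gives $f=0$, which proves (i). Straight curves therefore form a convex bicombing. Subsegments, reversals and isometric images of straight curves are straight, so (i) gives consistency, reversibility and invariance. Any convex bicombing consists of straight curves, and so equals this one. This proves (ii).

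Part~(iii) is \eqref{eq:rate} applied to $u^{(n)}$ and $(\gamma_{u,v}(i/n))_i$. For (iv), apply the criterion to $f=e_h\circ\gamma_{u,v}$. The inequality is trivial where $f(t)=0$, and follows from Proposition~\ref{prp:split}(iii) and straightness where $f(t)>0$.\qed

\subsection{Proof of Theorem 4.1}
By Assumption~\ref{ass:cm}(iii), every $h\in\cH$ is a $(K_0+\kappa)$-wall. Since $Z$ is connected and each edge lies in one side, $A_h\cap B_h\ne\emptyset$, so $\prec$ is irreflexive. If $h\prec k$ then $A_h\subset A_k$, so $\prec$ is transitive. The involution reverses the order by definition. We have $h\ne h^*$ because the sides are distinct, and $h\not\prec h^*$ because $A_h\ne\emptyset$.

If $h\prec k$ and $\iota(x)(h)>0$, then $x\in A_h$, so $x\notin B_k$ and $\iota(x)(k)=1$. Thus $\iota(x)\in\cU$.

For adjacent $x,y$, the values $\iota(x)(h)$ and $\iota(y)(h)$ differ by at most $1/2$, and they differ only if $x$ or $y$ lies in $A_h\cap B_h$. These overlaps are pairwise disjoint along a chain. Hence $d(\iota x,\iota y)\le1$, and $\iota$ is $1$-Lipschitz.

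If $y\in B_h$, then $\iota(y)(k)=0$ for all $k\prec h$, so $e_h(\iota y)\le1$. Consequently all depths are finite on $\iota(Z)$, and Assumption~\ref{ass:poc} holds. The group preserves $\prec$ and $*$, and $g\iota(x)=\iota(gx)$. It therefore preserves $\M$ and acts by isometries.

\begin{proof}[Proof of (i)]
The upper bound has been shown. The set $\{y\}$ is $K$-convex for a uniform $K$, because $\mu(y,y,z)\approx y$. Lemma~\ref{lem:sep} gives a chain of at least $\beta\rho(x,y)-O(1)$ half-spaces on which $\iota(y)=1$ and $\iota(x)=0$. This is the lower bound.
\end{proof}

\begin{proof}[Proof of (ii)]
We may assume $\cH\ne\emptyset$, since otherwise $\M$ is a point. For $u\in\M$, let $\mathcal A(u)=\{A_h:u(h)>0\}$. We first show that, for every $y\in Z$,
\begin{equation}\label{eq:near}
d(u,\iota y)\le\tfrac12+\sup_{A\in\mathcal A(u)}\rho(y,A).
\end{equation}
To bound $\phi_c(u)-\phi_c(\iota y)$, we may assume that $c$ is nonempty and $u>0$ on $c$. Let $h=\min c$, and let $a\in A_h$ be nearest to $y$. Then $\iota(a)(h)\ge1/2$, and $\iota(a)=1$ on the rest of $c$. Thus $\phi_c(u)-\phi_c(\iota a)\le1/2$, while $\phi_c(\iota a)-\phi_c(\iota y)\le\rho(y,A_h)$. This proves \eqref{eq:near}.

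The members of $\mathcal A(u)$ intersect pairwise. Indeed, $A_h\cap A_k=\emptyset$ means $h\prec k^*$, which forces $u(h)=0$ or $u(k)=0$.

Fix $x\in Z$, and apply Lemma~\ref{lem:sep} to $x$ and $A_h$, where $u(h)>0$. The resulting walls satisfy $h\prec h_i$, so $u(h_i)=1$, whereas $\iota(x)(h_i)=0$. Hence $\beta\rho(x,A_h)\le d(u,\iota x)+O(1)$, uniformly in $h$. Lemma~\ref{lem:helly} now gives a point $y$ within $O(1)$ of every member of $\mathcal A(u)$, with a constant independent of $u$. By \eqref{eq:near}, $d(u,\iota y)=O(1)$.
\end{proof}

\begin{proof}[Proof of (iii)]
Let $u=\med(\iota x,\iota y,\iota z)$. If $u(h)>0$, then two entries of $(x,y,z)$ lie in $A_h$, so $\mu(x,y,z)$ is at uniformly bounded distance from $A_h$. Apply \eqref{eq:near} to the point $\mu(x,y,z)$.
\end{proof}

\subsection{Proof of Corollary 4.1}
Closedness, equivariance and the inclusion $\iota(Y)\subset\mathcal C(Y)$ follow from the definitions. By \eqref{eq:orient}, $u(h)=0$ if and only if $e_h(u)=0$. Theorem~\ref{thm:cub}(iv) therefore shows that $\mathcal C(Y)$ is $\gamma$-convex.

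Let $u\in\mathcal C(Y)$, and choose $x\in Z$ with $d(u,\iota x)\le C$. Apply Lemma~\ref{lem:sep} to $Y$ and $x$. Since $A_{h_i^*}\cap Y=\emptyset$, we have $u(h_i)=1$, whereas $\iota(x)(h_i)=0$. Thus $m\le C$, and $\rho(x,Y)$ is bounded in terms of $K$ and the parameters of Assumption~\ref{ass:cm}. As $\iota$ is $1$-Lipschitz, the same is true of $d(u,\iota(Y))$.\qed

\end{document}
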